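# On the compactness problem for instantons in the Atiyah–Floer neck-stretching limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stretch the neck of a Heegaard splitting of a closed 3-manifold $Y$. We prove that $\mathrm{SU}(N)$ instantons of bounded energy on $\mathbf R\times Y$ subconverge to broken holomorphic strips in the singular moduli space of flat connections on the Heegaard surface. Reducible connections are allowed and no transversality is assumed. This establishes the compactness half of Atiyah's argument for the Atiyah–Floer conjecture in its original setting.

## 1 Introduction

Atiyah [Ati88] predicted that instantons on $\mathbf R\times Y$ degenerate to holomorphic strips when the neck of a Heegaard splitting of $Y$ is stretched. This prediction is the basis of the Atiyah–Floer conjecture; see [Sal95, Weh06] for surveys and [LL95] for an early unpublished approach. Dostoglou and Salamon [DS94] carried out the degeneration for mapping tori with a non-trivial $\mathrm{SO}(3)$-bundle. Fukaya [Fuk98], Duncan [Dun12] and Xu [Xu22] proved compactness theorems involving Lagrangian boundary conditions, and Daemi, Fukaya and Lipyanskiy [DFL21] proved a version of the conjecture for admissible bundles. In all of these results the bundle is chosen so that the moduli space of flat connections on the surface is smooth.

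In Atiyah's setting the bundle is trivial, the moduli space is singular, and both Lagrangians pass through its singular locus. Adiabatic limits of $\mathrm{SU}(N)$ instantons have been studied when there is no boundary. Products of closed surfaces are treated in [Che98, Nis10]. For torus fibres, Nishinou [Nis03] obtains convergence in rank two outside a countable set, and Datar, Jacob and Zhang [DJZ21] obtain it under a non-degeneracy assumption on the spectral covers.

This article proves compactness for Atiyah's degeneration in every rank and genus, up to the boundary and across the singular locus, together with an energy identity. To the author's knowledge, no such theorem was available. The regularity scale bound in Section 3 is modelled on the work of Walpuski and Zhang [WZ21] on generalized Seiberg–Witten equations.

### 1.1 Instantons and holomorphic strips

**Data 1.1.** Fix:

1. an integer $N\ge2$,
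2. a closed, connected, oriented Riemannian surface $\Sigma$ of genus $g\geq1$, and
3. handlebodies $H_0,H_1$ with $\partial H_0=\Sigma=-\partial H_1$, carrying metrics which are products near the boundary.

For $L>0$ set
$$Y_L:=H_0\cup([0,L]\times\Sigma)\cup H_1,\qquad X_L:=\mathbf R\times Y_L,\qquad \Omega_L:=\mathbf R\times[0,L].$$
Write $z=s+\mathrm it$ for the coordinate on $\Omega_L$, and orient $X_L$ by $ds\wedge dt\wedge\mathrm{vol}_\Sigma$. Let $\pi\colon X_L\to\Omega_L$ be the projection which collapses $\{s\}\times H_0$ to $(s,0)$ and $\{s\}\times H_1$ to $(s,L)$. Set $\Omega:=\Omega_1$ and $D_r(z):=\{z'\in\Omega_L:|z'-z|<r\}$.

Let $\mathscr B$ be the space of gauge equivalence classes of smooth $\mathrm{SU}(N)$-connections on $\Sigma$, with the metric
$$d([A],[A']):=\inf_h\|A-h^*A'\|_{L^2(\Sigma)}.$$
Let $M\subset\mathscr B$ be the set of flat classes, and let $\mathscr L_i\subset M$ consist of those which extend flatly over $H_i$. The intersection $\mathscr L_0\cap\mathscr L_1$ is the moduli space of flat connections on $Y=H_0\cup H_1$.

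By [NS65], $M$ is the projective variety of S-equivalence classes of semistable bundles of rank $N$ with trivial determinant. It is stratified by polystable type. Each stratum carries the Atiyah–Bott form $\omega(a,b)=-2\int_\Sigma\operatorname{tr}(a\wedge b)$. A holomorphic map $u$ from a connected Riemann surface to $M$ takes values in a single stratum outside a discrete set. Hence $u^*\omega$ is defined almost everywhere.

**Definition 1.2.** An **instanton** is a connection $A$ on the trivial $\mathrm{SU}(N)$-bundle over $X_L$ with $*F_A=-F_A$ and finite energy
$$\mathscr E(A):=\int_{X_L}|F_A|^2=\int_{X_L}\operatorname{tr}(F_A\wedge F_A).$$
Set
$$E(z,r):=\int_{\pi^{-1}(D_r(z))}|F_A|^2\qquad\text{and}\qquad v_A(z):=[A|_{\{z\}\times\Sigma}]\in\mathscr B.$$
Define $u_A\colon\Omega\to\mathscr B$ by $u_A(z):=v_A(Lz)$. Let $\nu_A$ be the push-forward of $|F_A|^2\mathrm{vol}$ to $\Omega$ under $\pi/L$.

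**Definition 1.3.** A **holomorphic strip** is a continuous map $u\colon\Omega\to M$ such that:

1. $u$ is holomorphic in the interior and has finite area $\int u^*\omega$,
2. $u(\mathbf R\times\{i\})\subset\mathscr L_i$ for $i=0,1$, and
3. $u(s,\cdot)$ converges uniformly to points $u(\pm\infty)\in\mathscr L_0\cap\mathscr L_1$ as $s\to\pm\infty$.

On $\Omega_L\times\Sigma$ write $F_A=\phi\,ds\wedge dt+ds\wedge B+dt\wedge B'+F_\Sigma$. The instanton equation is
$$B'=*B\qquad\text{and}\qquad\phi=-*F_\Sigma.\tag{1.4}$$

**Remark 1.5.** After rescaling $\Omega_L$ to $\Omega$, the second equation becomes $\varepsilon^2\phi=-*F_\Sigma$ with $\varepsilon=1/L$. This has the shape of the blown-up equation $\varepsilon^2F=\mu(\Phi)$ of [WZ21]. The spinor is replaced by the connection on $\Sigma$, and the moment map is its curvature. The linearization of this moment map fails to be surjective exactly at the reducible connections.

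### 1.2 A small energy theorem

The analytic core of this article is the following estimate. Its constants do not deteriorate near reducible connections or near the boundary.

**Theorem 1.6.** *There are constants $\delta,c>0$ and $\alpha\in(0,1)$, depending only on Data 1.1, with the following property. If $A$ is an instanton on $X_L$, $z\in\Omega_L$, $2\le R\le L/2$, and $E(z,R)\le\delta$, then:*

1. *$E(z,r)\le c\,(r/R)^{2\alpha}E(z,R)$ for every $r\in[1,R]$.*
2. *$|F_A|\le cR^{-\alpha}E(z,R)^{1/2}$ on $\pi^{-1}(D_{R/2}(z))$.*
3. *$d(v_A(z'),v_A(z''))\le c\,(|z'-z''|/R)^{\alpha}E(z,R)^{1/2}$ for all $z',z''\in D_{R/2}(z)$.*

**Remark 1.7.** As in [WZ21], transversality of the moment map is not needed. It suffices to have an integral estimate for the component of the curvature which the linearized moment map misses. Such an estimate yields curvature decay, Hölder bounds across the degenerate locus, and a lower bound on a regularity scale by a power of the distance to degeneracy.

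Here that component enters the Chern–Simons functional of $S^1\times\Sigma$, paired with the holonomy around $S^1$. We estimate this holonomy by the curvature it encloses. Isoperimetric inequalities for local action functionals are a standard tool; see [Weh05, Zil09, Xu22]. The holonomy estimate is what makes such an inequality usable at reducible connections.

### 1.3 A compactness theorem for the neck-stretching limit

For an instanton $A$ on $X_L$ with $L\geq 4$, the limits $u_A(\pm\infty)\in\mathscr L_0\cap\mathscr L_1$ exist; see Proposition 5.3.

**Theorem 1.8.** *Let $A_n$ be non-flat instantons on $X_{L_n}$ with $L_n\to\infty$ and $\sup_n\mathscr E(A_n)<\infty$. After passing to a subsequence, there are an integer $m\ge1$, numbers $s_n^1<\dots<s_n^m$ with $s_n^{j+1}-s_n^j\to\infty$, holomorphic strips $u^1,\dots,u^m$, finite sets $S^j\subset\Omega$, and positive integers $k^j_z$ for $z\in S^j$ such that the following hold:*

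1. *For every $j$:*

   (a) *$u_{A_n}(s_n^j+\cdot)$ converges to $u^j$ uniformly on compact subsets of $\Omega\setminus S^j$, with respect to $d$ and in the quotient $C^\infty$ topology.*

   (b) *The translates of $\nu_{A_n}$ by $-s_n^j$ converge weakly to the non-zero measure*
   $$(u^j)^*\omega+8\pi^2\sum_{z\in S^j}k^j_z\delta_z.$$

   (c) *Let $K$ be a compact set of interior points of $\Omega\setminus S^j$ on which $u^j$ is irreducible. Then $L_n|F_{A_n}|$ and $L_n^2|(F_{A_n})_\Sigma|$ are uniformly bounded over $L_n(s_n^j+K)$.*

2. *The ends match:*
$$u^1(-\infty)=\lim_n u_{A_n}(-\infty),\qquad u^j(+\infty)=u^{j+1}(-\infty),\qquad u^m(+\infty)=\lim_n u_{A_n}(+\infty).$$

3. *All of the energy is accounted for:*
$$\lim_n\mathscr E(A_n)=\sum_{j=1}^m\Big(\int_\Omega(u^j)^*\omega+8\pi^2\sum_{z\in S^j}k_z^j\Big).$$

**Remark 1.9.** The sets $S^j$ may meet the boundary, and the strips may lie entirely in the singular locus of $M$. If $\limsup\mathscr E(A_n)<8\pi^2$, then every $S^j$ is empty.

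**Remark 1.10.** Theorem 1.8 does not prove the Atiyah–Floer conjecture. That would also require a Lagrangian Floer theory in $M$, a treatment of perturbations, and a gluing theorem. We determine the energy of the bubbles, but not the bubbles themselves.

The theorem does produce holomorphic strips which run into the most singular point of $M$.

**Corollary 1.11.** *Let $Y$ be the Poincaré homology sphere and $N=2$. For every Heegaard splitting and every conformal structure on $\Sigma$, there is a holomorphic strip of area $\pi^2/15$ with one end at the trivial connection and the other at an irreducible connection.*

**Conventions.** The letter $c$ stands for positive constants which depend only on Data 1.1 and may change from line to line. We write $\Delta=\partial_s^2+\partial_t^2$.

The manifolds $X_L$ have uniformly bounded geometry and $\pi$ is $1$-Lipschitz. Therefore, Uhlenbeck's estimate [DK90, Chapter 4] provides $\delta_0\in(0,1]$ and constants $c_j$ such that every instanton satisfies
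$$E(z,1)\le\delta_0\quad\Longrightarrow\quad\sup_{\pi^{-1}(z)}|\nabla_A^jF_A|^2\le c_jE(z,1).\tag{1.12}$$
By Uhlenbeck's compactness theorem, the classes $v_A(z)$ with $E(z,1)\le\delta_0$ lie in a fixed subset $\mathscr K\subset\mathscr B$ which is compact in the quotient $C^\infty$ topology. On $\mathscr K$ this topology agrees with the one induced by $d$.

## 2 The Chern–Simons functional

This section proves Theorem 1.6. For a unitary connection on the trivial bundle over a closed oriented $3$-manifold $W$, set
$$\mathrm{CS}(A):=\int_W\operatorname{tr}\big(A\wedge dA+\tfrac23A\wedge A\wedge A\big).$$
Modulo $8\pi^2\mathbf Z$, this is invariant under $\mathrm U(N)$ gauge transformations. If $A=A'+a$, then
$$\mathrm{CS}(A)-\mathrm{CS}(A')=\int_W\operatorname{tr}\big(a\wedge(F_A+F_{A'})-\tfrac13a\wedge a\wedge a\big).\tag{2.1}$$
We use repeatedly that the holonomies along two homotopic paths differ by at most a constant times the integral of $|F_A|$ over the homotopy.

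### 2.1 An isoperimetric inequality

**Definition 2.2.** The disc $D_r(z)$ is **round** if it is disjoint from $\partial\Omega_L$, or if $z\in\partial\Omega_L$ and $r\le L/2$. Set $C_r(z):=\{z'\in\Omega_L:|z'-z|=r\}$. For an instanton $A$ define
$$f(z'):=\max_{\{z'\}\times\Sigma}|F_A|\qquad\text{and}\qquad\kappa(z,r):=\int_{C_r(z)}f+\sup_{\pi^{-1}(C_r(z))}|F_A|.$$

**Proposition 2.3.** *If $A$ is an instanton and $D_r(z)$ is round, then, with $\kappa=\kappa(z,r)$,*
$$\operatorname{dist}\big(E(z,r),8\pi^2\mathbf Z\big)\le c\kappa^2+c\kappa\min\{r^{-1},E(z,r)^{1/2}\}.$$
*In particular, if $E(z,r)\le1$, then $E(z,r)\le c\kappa^2$.*

Two estimates on fixed $3$-manifolds go into the proof. The first is used at the boundary and the second in the interior.

**Proposition 2.4.** *Let $W$ be a closed, connected, oriented Riemannian $3$-manifold with free fundamental group. There is a constant $c=c(W,N)$ such that every $\mathrm{SU}(N)$-connection $A$ over $W$ satisfies*
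$$\operatorname{dist}(\mathrm{CS}(A),8\pi^2\mathbf Z)\le c\|F_A\|_{L^\infty}^2.$$

*Proof.* Set $\kappa:=\|F_A\|_{L^\infty}$. Since the left-hand side is bounded, we may assume that $\kappa$ is small.

Fix loops based at $p\in W$ which freely generate $\pi_1(W,p)$. Let $A_\rho$ be the flat connection with the same fibre at $p$ and the same holonomy along these loops as $A$.

Cover $W$ by finitely many convex balls $U_\beta$, and join their centres to $p$ by fixed paths. Parallel transport along such a path, and then radially, with respect to both connections. This defines unitary isomorphisms $h_\beta$ over $U_\beta$ from the bundle of $A_\rho$ to that of $A$, with $|\nabla h_\beta|\le c\kappa$.

A point of $U_\beta\cap U_{\beta'}$ determines a loop of bounded length. This loop is homotopic to a word in the generators through a homotopy of bounded area. The two connections have the same holonomy along the word. Hence $|h_\beta-h_{\beta'}|\le c\kappa$.

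For a partition of unity $(\chi_\beta)$, the map $h:=\sum\chi_\beta h_\beta$ therefore satisfies $|\nabla h|+|h^*h-1|\le c\kappa$. Its unitary part $h(h^*h)^{-1/2}$ carries $A_\rho$ to a flat connection $A'$ with $|A-A'|\le c\kappa$. By (2.1), $|\mathrm{CS}(A)-\mathrm{CS}(A')|\le c\kappa^2$.

Representations of a free group can be deformed to the trivial one, and $\mathrm{CS}$ is constant along paths of flat connections. Thus $\mathrm{CS}(A')\in8\pi^2\mathbf Z$. ∎

**Proposition 2.5.** *Let $A$ be an $\mathrm{SU}(N)$-connection over $(\mathbf R/\mathbf Z)\times\Sigma$. Let $A_0$ be its restriction to $\{0\}\times\Sigma$, and let $h\colon\Sigma\to\mathrm{SU}(N)$ be its holonomy around the circle, based at $0$. Then*
$$\operatorname{dist}(\mathrm{CS}(A),8\pi^2\mathbf Z)\le c\|F_A\|_{L^\infty}^2+c\int_\Sigma|h-1|\,|F_{A_0}|.$$

*Proof.* Again we may assume that $\kappa:=\|F_A\|_{L^\infty}$ is small. Since $|d_{A_0}h|\le c\kappa$, the spectrum of $h$ varies by at most $c\kappa$ over $\Sigma$. Hence there is a point $w$ on the left half of the unit circle whose distance from the spectrum of $h(y)$ is at least $c^{-1}$ for every $y\in\Sigma$.

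Let $\xi:=\log h$, using the branch which is cut at $w$ and has $\log1=0$. This is a smooth map $\Sigma\to\mathfrak u(N)$ with
$$|\xi|\le c|h-1|\qquad\text{and}\qquad|d_{A_0}\xi|\le c\kappa.$$

Let $P_\theta$ be the parallel transport from $\{0\}\times\Sigma$ to $\{\theta\}\times\Sigma$. In the frame $P_\theta$ we have $A=A_0+b(\theta)$, with $|b|\le c\kappa$ for $\theta\in[0,1]$. The frame $P_\theta e^{-\theta\xi}$ is periodic. In this frame $A=A'+a$ with
$$A':=A_0-\xi\,d\theta\qquad\text{and}\qquad a:=e^{\theta\xi}\,b\,e^{-\theta\xi}+e^{\theta\xi}d_{A_0}e^{-\theta\xi}.$$
Both $a$ and $F_{A'}=F_{A_0}-d_{A_0}\xi\wedge d\theta$ are bounded by $c\kappa$. By (2.1), $|\mathrm{CS}(A)-\mathrm{CS}(A')|\le c\kappa^2$.

The pull-back of $A_0$ has vanishing Chern–Simons form. A second application of (2.1) therefore gives $|\mathrm{CS}(A')|=2|\int_\Sigma\operatorname{tr}(\xi F_{A_0})|$. ∎

**Example 2.6.** The last term in Proposition 2.5 cannot be dropped. Let $\sigma_1,\sigma_2,\sigma_3$ be a basis of $\mathfrak{su}(2)$. On $T^3$ the connection $\tau\sum\sigma_jdx^j$ has curvature of order $\tau^2$ and Chern–Simons invariant of order $\tau^3$.

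*Proof of Proposition 2.3.* We may assume $\kappa>0$, since otherwise any parametrization works in what follows. Choose a smooth positive function $\tilde f\ge f$ on $C_r(z)$ with $\int\tilde f\le2\kappa$. Parametrize $C_r(z)$ by $\gamma\colon[0,1]\to C_r(z)$ with constant speed with respect to $\tilde f|dz|$. Then
$$|\gamma'|\,(f\circ\gamma)\le2\kappa\qquad\text{and}\qquad f\circ\gamma\le\kappa.$$
Thus the pull-back of $A$ to $[0,1]\times\Sigma$ has curvature bounded by $c\kappa$ with respect to the fixed product metric, however large $r$ is.

Suppose that $z$ lies on the boundary component corresponding to $H_i$. The boundary of $\pi^{-1}(D_r(z))$ is then parametrized by the double
$$W=H_i\cup([0,1]\times\Sigma)\cup(-H_i),$$
whose fundamental group is free. A fixed reparametrization of the collars makes the map $W\to X_L$ smooth. The pull-back of $A$ to $W$ has curvature at most $c\kappa$. By Stokes' theorem its Chern–Simons invariant is $\pm E(z,r)$. Proposition 2.4 gives the assertion.

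Suppose that $D_r(z)$ is disjoint from the boundary. Choose $\gamma(0)$ to be a minimum of $f$ on $C_r(z)$, and apply Stokes' theorem and Proposition 2.5. By the choice of $\gamma(0)$, we have $|F_{A_0}|\le\kappa/r$. The circle $C_r(z)\times\{y\}$ bounds the disc $D_r(z)\times\{y\}$, so
$$\int_\Sigma|h-1|\le c\min\Big\{1,\int_{D_r(z)\times\Sigma}|F_A|\Big\}\le c\min\{1,rE(z,r)^{1/2}\}.$$
Multiplying these two bounds gives the asserted inequality.

If $E(z,r)\le1$, then the left-hand side of that inequality is $E(z,r)$. The term $c\kappa E(z,r)^{1/2}$ can then be absorbed. ∎

### 2.2 Curvature decay

**Proposition 2.7.** *There is a constant $\alpha\in(0,1)$ such that, if $1\le r\le R\le L/2$ and $E(z,R)\le\delta_0$, then*
$$E(z,r)\le c\,(r/R)^{2\alpha}E(z,R).$$

We first locate a circle on which $\kappa$ is controlled by the energy of an annulus.

**Proposition 2.8.** *Suppose that $R\ge1$, that $D_{4R}(z)$ is round, and that $a:=E(z,4R)-E(z,R)\le\delta_0$. Then $\kappa(z,r)^2\le ca$ for some $r\in[2R,3R]$. Consequently,*
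$$\operatorname{dist}\big(E(z,R),8\pi^2\mathbf Z\big)\le ca+cR^{-1}a^{1/2}.$$

*Proof.* If $2R\le|z'-z|\le3R$, then $D_1(z')\subset D_{4R}(z)\setminus D_R(z)$. By (1.12), $|F_A|^2\le cE(z',1)\le ca$ on $\pi^{-1}(z')$.

By Fubini's theorem, the integral of $f^2$ over the set of such $z'$ is at most $ca$. Hence $\int_{C_r(z)}f^2\le ca/R$ for some $r\in[2R,3R]$. The Cauchy–Schwarz inequality gives $\kappa(z,r)^2\le ca$.

The last assertion follows from Proposition 2.3 and $0\le E(z,r)-E(z,R)\le a$. ∎

*Proof of Proposition 2.7.* Suppose that $\rho\ge1$, that $D_{4\rho}(z)$ is round, and that $E(z,4\rho)\le\delta_0$. Propositions 2.3 and 2.8 give
$$E(z,\rho)\le c\big(E(z,4\rho)-E(z,\rho)\big),\qquad\text{that is,}\qquad E(z,\rho)\le\tfrac{c}{c+1}E(z,4\rho).$$
Iterating this proves the assertion whenever $D_R(z)$ is round.

In general, let $z'$ be a boundary point closest to $z$, and set $\ell:=|z-z'|$. We may assume $r<R/4$. If $\ell\ge R/4$, apply the round case to $D_{R/4}(z)$. Otherwise set $r':=\max\{r,\ell\}$. The round case at $z'$ gives
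$$E(z,r')\le E(z',2r')\le c\,(r'/R)^{2\alpha}E(z',R/2)\le c\,(r'/R)^{2\alpha}E(z,R).$$
If $r<\ell$, combine this with the round case for $D_\ell(z)$. ∎

### 2.3 Proof of Theorem 1.6

Set $\delta:=\delta_0$. Part (1) is Proposition 2.7.

For $z'\in D_{R/2}(z)$, apply Proposition 2.7 to $D_{R/2}(z')$. With $r=1$ and (1.12), this gives part (2). Using Proposition 2.7 for $r\ge1$ and part (2) for $r\le1$, we obtain
$$\int_{(D_r(z')\cap D_{R/2}(z))\times\Sigma}|F_A|^2\le c\,(r/R)^{2\alpha}E(z,R)\qquad\text{for every }r>0.$$

Along a segment in $\Omega_L$, choose a gauge in which the component of $A$ along the segment vanishes. This shows that the function $d(v_A(\cdot),v_A(z''))$ is locally Lipschitz, with gradient at most $\|F_A\|_{L^2(\{\cdot\}\times\Sigma)}$. Morrey's Dirichlet growth theorem on the convex set $D_{R/2}(z)$ gives part (3). ∎

## 3 The regularity scale

**Definition 3.1.** For $[A]\in\mathscr B$ set
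$$\lambda([A]):=\min\Big\{1,\ \inf_{0\ne\xi\in\Omega^0(\Sigma,\mathfrak{su}(N))}\frac{\|d_A\xi\|_{L^2}}{\|\xi\|_{L^2}}\Big\}.$$
The **regularity scale** of an instanton $A$ at an interior point $z$ is
$$r_A(z):=\sup\big\{r\le\operatorname{dist}(z,\partial\Omega_L):\ r|F_A|+r^2|F_\Sigma|\le1\text{ on }D_r(z)\times\Sigma\big\}.$$

The function $\lambda$ vanishes exactly at the reducible connections. It takes over the role played by $|\Phi|$ in [WZ21]. When $\lambda$ is bounded below, estimates of the following kind go back to [DS94].

**Proposition 3.2.** *In the situation of Theorem 1.6, if $D_R(z)$ is disjoint from $\partial\Omega_L$, then*
$$r_A(z)\ge c^{-1}\lambda(v_A(z))^{1/\alpha}R.$$

To apply the Hölder bound we need the following.

**Proposition 3.3.** *The function $\lambda$ is Lipschitz with respect to $d$.*

*Proof.* Suppose $\lambda([A])<1$, and let $\xi$ be an $L^2$-normalized lowest eigensection of $d_A^*d_A$. By Kato's inequality and Moser iteration, $\|\xi\|_{L^\infty}\le c$. Therefore $\|d_{A'}\xi\|_{L^2}\le\lambda([A])+c\|A-A'\|_{L^2}$. This shows
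$$\lambda([A'])\le\lambda([A])+c\,d([A],[A']).$$
The same inequality is trivial if $\lambda([A])=1$. ∎

*Proof of Proposition 3.2.* Set $\lambda:=\lambda(v_A(z))$ and $\rho:=\sigma\lambda^{1/\alpha}R$, where $\sigma>0$ is a small constant. If $\rho\le32$, the assertion follows from Theorem 1.6(2). Assume $\rho>32$.

In what follows, norms and the operators $d_A,d_A^*$ refer to the fibre $\Sigma$. Set $e:=\|B\|_{L^2}^2+\|\phi\|_{L^2}^2$. If $\sigma$ is small, then Theorem 1.6, Proposition 3.3 and (1.12) give
$$\lambda\circ v_A\ge\lambda/2\quad\text{and}\quad e\le c\sigma^{2\alpha}\lambda^2\quad\text{on }D_\rho(z),\qquad\int_{D_\rho(z)}e\le c\sigma^{2\alpha}\lambda^2.$$

By (1.4), the Weitzenböck formula for $F_A$ on the product $\Omega_L\times\Sigma$ has the components
$$\begin{aligned}(\nabla_s^2+\nabla_t^2)B&=(d_Ad_A^*+d_A^*d_A)B+O(|\phi||B|),\\(\nabla_s^2+\nabla_t^2)\phi&=d_A^*d_A\phi+O(|B|^2).\end{aligned}\tag{3.4}$$
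With $q:=\|d_AB\|_{L^2}^2+\|d_A^*B\|_{L^2}^2+\|d_A\phi\|_{L^2}^2$, it follows that
$$\tfrac12\Delta e\ge q-c\|\phi\|_{L^2}\|B\|_{L^4}^2.$$
We have $\|\phi\|_{L^2}\le2\lambda^{-1}q^{1/2}$. The Gagliardo–Nirenberg and Kato inequalities, together with the Weitzenböck formula on $\Sigma$, give $\|B\|_{L^4}^2\le ce^{1/2}(q^{1/2}+e^{1/2})$. For small $\sigma$ we conclude that
$$\Delta e\ge-c\lambda^{-2}e^2.$$
Since $\lambda^{-2}\int e$ is small, Heinz's mean value inequality [MS12, Section 4.3] yields $e\le c\lambda^2\rho^{-2}$ on $D_{\rho/2}(z)$. By (1.12), $|F_A|\le c\lambda/\rho$ over $D_{\rho/4}(z)$.

The second line of (3.4) now shows that $e_0:=\|\phi\|_{L^2}^2$ satisfies
$$\Delta e_0\ge\tfrac14\lambda^2(e_0-c\rho^{-4})\qquad\text{on }D_{\rho/4}(z).$$
By the maximum principle, on $D_{\rho/8}(z)$,
$$e_0\le c\rho^{-4}+c\lambda^2\rho^{-2}\exp(-\lambda\rho/c)\le c\rho^{-4}.$$
The same line of (3.4) shows that $|\phi|$ is subharmonic in four dimensions up to an error $c\rho^{-2}$. The mean value inequality on balls of fixed size gives $|F_\Sigma|=|\phi|\le c\rho^{-2}$ over $D_{\rho/16}(z)$. Hence $r_A(z)\ge\rho/c$. ∎

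## 4 Convergence on compact subsets

**Proposition 4.1.** *Let $A_n$ be instantons on $X_{L_n}$ of bounded energy, with $L_n\to\infty$. After passing to a subsequence, there are a finite set $S\subset\Omega$, positive integers $k_z$ for $z\in S$, and a continuous map $u\colon\Omega\to M$ such that the following hold:*

1. *$u$ satisfies conditions (1) and (2) of Definition 1.3.*
2. *$u_{A_n}\to u$ locally uniformly on $\Omega\setminus S$, with respect to $d$ and in the quotient $C^\infty$ topology.*
3. *$\nu_{A_n}\to u^*\omega+8\pi^2\sum_{z\in S}k_z\delta_z$ weakly.*
4. *The bounds of Theorem 1.8(1c) hold.*

The proof occupies the rest of this section. Write $u_n:=u_{A_n}$ and $\nu_n:=\nu_{A_n}$. After passing to a subsequence, $\nu_n$ converges weakly to a finite measure $\nu$. Let $S$ be the set of atoms of $\nu$.

### 4.1 The atoms

Fix $z\in\Omega$ and set $p(r):=\nu(D_r(z)\setminus\{z\})$, which tends to zero with $r$. For small $r$, Proposition 2.8 applies at $L_nz$ with $R=rL_n$ once $n$ is large. The term $R^{-1}a^{1/2}$ disappears as $n\to\infty$. Therefore, for all but countably many small $r$,
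$$\operatorname{dist}\big(\nu(\{z\})+p(r),\,8\pi^2\mathbf Z\big)\le c\big(p(4r)-p(r)\big).$$
Letting $r\to0$ shows that $\nu(\{z\})=8\pi^2k_z$ for an integer $k_z$. In particular, $S$ is finite.

For small $r$ the inequality now reads $p(r)\le c(p(4r)-p(r))$. Iterating, we find $\beta>0$ with
$$p(r)=O(r^{2\beta}).\tag{4.2}$$

### 4.2 The limit map

Every point of $\Omega\setminus S$ is the centre of a disc whose $\nu_n$-measure is at most $\delta$ for all large $n$. By Theorem 1.6, the following hold locally on $\Omega\setminus S$:

- the maps $u_n$ take values in $\mathscr K$,
- they are uniformly Hölder continuous, and
- $|F_{A_n}|$ tends to zero uniformly, including over the handlebodies.

By the Arzelà–Ascoli theorem, a subsequence converges locally uniformly to a map $u\colon\Omega\setminus S\to M$.

Over a boundary point, the holonomy of $A_n$ around any curve on $\Sigma$ which bounds a disc in $H_i$ tends to the identity. Hence $u$ takes values in $\mathscr L_i$ there.

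Let $z\in S$. The set $D_{2r}(z)\setminus D_r(z)$ is connected, and it is covered by a bounded number of discs of radius $r/4$ centred in it. For small $r$, Theorem 1.6(3) bounds the diameter of its image under $u$ by $c\,p(4r)^{1/2}$. By (4.2), these bounds are summable over dyadic $r$. Thus $u$ extends continuously to $\Omega$. The boundary condition persists because $\mathscr L_i$ is closed.

Let $K$ be as in Theorem 1.8(1c). Then $\lambda\circ u_n$ is bounded below on $K$ for large $n$. Proposition 3.2, with $R$ a small fixed multiple of $L_n$, bounds $r_{A_n}/L_n$ from below on $L_nK$. This proves (4).

### 4.3 Holomorphicity

We use the following standard facts [NS65, AB83, Das92]. The connections on $\Sigma$ whose $\bar\partial$-operator is semistable form an open set in the $C^\infty$ topology. The map $\mathrm{gr}$ sending such a connection to its S-equivalence class is continuous and restricts to the identity on $M$. It sends holomorphic families of bundles to holomorphic maps.

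An instanton has $F^{0,2}=0$ on $\Omega_L\times\Sigma$. It therefore defines a holomorphic family of bundles over the interior of $\Omega_L$.

On compact subsets of the interior of $\Omega\setminus S$, the maps $\mathrm{gr}\circ u_n$ are thus defined and holomorphic for large $n$. They converge uniformly to $u$. Hence $u$ is holomorphic there. By Riemann's extension theorem, it is also holomorphic at the interior points of $S$.

### 4.4 The limit measure in the interior

Let $z_0\notin S$ be an interior point. By [Fal93], there is a holomorphic bundle $V\ne0$ on $\Sigma$ whose tensor product with the polystable bundle $u(z_0)$ has no cohomology. Fix a Hermitian metric on $V$.

For $[A]$ near $u(z_0)$, the zeta-regularized determinant of $\bar\partial_{A,V}^*\bar\partial_{A,V}$ is positive. It is gauge invariant and continuous in the $C^\infty$ topology. The curvature formula for the Quillen metric [Qui85, BGS88] states that a fixed multiple $\psi$ of its logarithm satisfies
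$$\mathrm i\partial\bar\partial\big(\psi([A|_{\{z\}\times\Sigma}])\big)=\int_\Sigma\operatorname{tr}(F_A\wedge F_A).\tag{4.3}$$
Here $A$ is the Chern connection of any Hermitian holomorphic bundle on $U\times\Sigma$ with $\operatorname{tr}F_A=0$, whose restrictions to the fibres lie in the domain of $\psi$.

Near $z_0$, (4.3) says that $\nu_n=\mathrm i\partial\bar\partial(\psi\circ u_n)$. Since $\psi\circ u_n\to\psi\circ u$ uniformly, $\nu=\mathrm i\partial\bar\partial(\psi\circ u)$.

Outside a discrete set, $u$ is locally the classifying map of a holomorphic family of polystable bundles of constant type. Such a family carries a smooth fibrewise flat metric, which can be normalized so that $\operatorname{tr}F=0$. For this metric the right-hand side of (4.3) is $u^*\omega$. Since $\nu$ has no atoms outside $S$, we conclude that $\nu=u^*\omega$ in the interior of $\Omega\setminus S$. In particular, $u$ has finite area.

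### 4.5 The limit measure on the boundary

It remains to show that $\nu(\partial\Omega\setminus S)=0$. Let $D$ be a small disc centred at a point of $\partial\Omega\setminus S$. Let $f_n$ be the function of Definition 2.2 for $A_n$, and set $\tilde f_n(z):=L_nf_n(L_nz)$.

By (1.12) and Fubini's theorem, $\tilde f_n$ is bounded in $L^2(D)$. After passing to a subsequence, it has a weak limit $\tilde f\in L^2(D)$.

Let $z\in\partial\Omega$ with $D_{2r}(z)\subset D$. Since $|F_{A_n}|\to0$ uniformly over $D$, Proposition 2.3 gives, uniformly in $r'\in[r,2r)$,
$$\nu_n(D_r(z))^{1/2}\le c\int_{C_{r'}(z)}\tilde f_n+o(1).$$
Average over $r'$, let $n\to\infty$, and apply the Cauchy–Schwarz inequality. This yields
$$\nu(D_r(z))\le c\Big(r^{-1}\int_{D_{2r}(z)}\tilde f\Big)^2\le c\int_{D_{2r}(z)}\tilde f^2.$$

Cover a compact interval $I\subset D\cap\partial\Omega$ by such discs with bounded overlap. Then $\nu(I)$ is at most $c$ times the integral of $\tilde f^2$ over the $2r$-neighbourhood of $I$. This integral tends to zero with $r$, so $\nu(I)=0$. The proof of Proposition 4.1 is complete. ∎

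## 5 Proof of Theorem 1.8

### 5.1 Long strips of small energy

Let $\mathscr C\subset\mathbf R$ be the set of Chern–Simons invariants of flat $\mathrm{SU}(N)$-connections on $Y$, in all gauges. For an instanton $A$ on $X_L$ set
$$\mathrm{cs}(s):=\mathrm{CS}(A|_{\{Ls\}\times Y_L}),\qquad\text{so that}\qquad\mathrm{cs}'(s)=L\int_{\{Ls\}\times Y_L}|F_A|^2.$$

**Proposition 5.1.** *The set $\mathscr C$ is finite modulo $8\pi^2\mathbf Z$. There is a constant $\theta\in(0,\frac12]$ such that, for every $L\ge4$ and every instanton on $X_L$,*
$$\operatorname{dist}(\mathrm{cs}(s),\mathscr C)^{2-2\theta}\le c\,\mathrm{cs}'(s).\tag{5.2}$$

*Proof.* We use the Łojasiewicz–Simon inequality [Sim83; MMR94, Chapter 4]. It states that every flat connection $A_*$ on $Y_1$ has a $W^{1,2}$-neighbourhood on which
$$|\mathrm{CS}(A)-\mathrm{CS}(A_*)|^{1-\theta_*}\le c_*\|F_A\|_{L^2}$$
for some $\theta_*\in(0,\frac12]$ and $c_*>0$.

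By Uhlenbeck's theorem, a sequence of connections on $Y_1$ with $\|F\|_{L^2}\to0$ subconverges in $W^{1,2}$, up to gauge, to a flat connection. These two facts give the finiteness assertion. They also give uniform constants $\theta,c$ such that
$$\operatorname{dist}(\mathrm{CS}(A),\mathscr C)^{1-\theta}\le c\|F_A\|_{L^2(Y_1)}$$
for all connections on $Y_1$, since the left-hand side is bounded.

Choose a diffeomorphism $Y_1\to Y_L$ which is the identity on $H_0$ and $H_1$ and stretches the interval by a factor between $1$ and $2L$. The pull-back of $A|_{\{Ls\}\times Y_L}$ satisfies $\|F\|_{L^2(Y_1)}^2\le c\,\mathrm{cs}'(s)$. This proves (5.2). ∎

**Proposition 5.3.** *Let $L\ge4$, let $A$ be an instanton on $X_L$, and let $I\subset\mathbf R$ be an interval, possibly unbounded. Denote by $I^+$ its $1$-neighbourhood. If $\nu_A(I^+\times[0,1])\le\eta\le\delta$, then*
$$\operatorname{diam}u_A(I\times[0,1])\le c\eta^\theta.$$
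*In particular, the limits $u_A(\pm\infty)$ exist and lie in $\mathscr L_0\cap\mathscr L_1$.*

*Proof.* Let $a<b$ be points of $I$. We have $\mathrm{cs}'=0$ almost everywhere on $\mathrm{cs}^{-1}(\mathscr C)$. By the Cauchy–Schwarz inequality and (5.2),
$$\int_0^1d\big(u_A(a,t),u_A(b,t)\big)\,dt\le\int_a^b\mathrm{cs}'(s)^{1/2}\,ds\le c\int_{\mathrm{cs}(a)}^{\mathrm{cs}(b)}\operatorname{dist}(x,\mathscr C)^{\theta-1}dx\le c\eta^\theta.$$
By Theorem 1.6(3) with $R=L/2$, the images of $\{a\}\times[0,1]$ and $\{b\}\times[0,1]$ have diameter at most $c\eta^{1/2}$. This proves the first assertion.

Since $A$ has finite energy, $u_A(s,t)$ is therefore Cauchy in $\mathscr K$ as $s\to\pm\infty$, uniformly in $t$. By (1.12), the curvature tends to zero along the ends. As in Section 4.2, the limits lie in both $\mathscr L_0$ and $\mathscr L_1$. ∎

### 5.2 Conclusion of the proof

Let $\mathrm{cs}_n$ be the function associated with $A_n$. It is non-decreasing and its derivative is integrable. By (5.2), $\mathrm{cs}_n(\pm\infty)\in\mathscr C$.

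Subtract multiples of $8\pi^2$ and pass to a subsequence, so that these two limits are independent of $n$. They are distinct because $A_n$ is not flat. List the elements of $\mathscr C$ between them as
$$\mathrm{cs}_n(-\infty)=\gamma_0<\gamma_1<\dots<\gamma_q=\mathrm{cs}_n(+\infty).$$
For $l=1,\dots,q$, choose $t_n^l$ with $\mathrm{cs}_n(t_n^l)=\frac12(\gamma_{l-1}+\gamma_l)$.

By (5.2), for every $\eta>0$ there is a $T>0$, independent of $n$, such that
$$\mathrm{cs}_n(t_n^l-T)\le\gamma_{l-1}+\eta\qquad\text{and}\qquad\mathrm{cs}_n(t_n^l+T)\ge\gamma_l-\eta.\tag{5.4}$$

After passing to a subsequence, each difference $t_n^{l+1}-t_n^l$ is either bounded or tends to infinity. Group consecutive indices whose differences are bounded. Let $m$ be the number of groups, and let $s_n^j$ be the first time in the $j$-th group.

Apply Proposition 4.1 to the translates of $A_n$ by $-L_ns_n^j$. This gives $u^j$, $S^j$, $k_z^j$, and limit measures $\nu^j$. If the $j$-th group consists of $l_1,\dots,l_2$, then (5.4) shows that
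$$\nu^j(\Omega)=\gamma_{l_2}-\gamma_{l_1-1}>0.\tag{5.5}$$
This proves (1a)–(1c). Summing (5.5) over $j$ proves (3).

Let $\eta\in(0,\delta]$. By (5.4), for large $T$ and all sufficiently large $n$, the $1$-neighbourhood of each of the intervals
$$(-\infty,s_n^1-T],\qquad[s_n^j+T,\,s_n^{j+1}-T],\qquad[s_n^m+T,\infty)$$
carries energy at most $\eta$. By Proposition 5.3, $u_{A_n}$ maps the strip over each of these intervals to a set of diameter at most $c\eta^\theta$.

Let $n\to\infty$ and then $\eta\to0$. It follows that each $u^j$ has uniform limits as $s\to\pm\infty$, and that these limits match as asserted in (2). They lie in $\mathscr L_0\cap\mathscr L_1$ by the boundary conditions. Thus each $u^j$ is a holomorphic strip, and Theorem 1.8 is proved. ∎

### 5.3 Proof of Corollary 1.11

The Poincaré sphere carries three flat $\mathrm{SU}(2)$-connections up to gauge, all non-degenerate. Up to a common sign, their Chern–Simons invariants are $8\pi^2$ times $0$, $\frac1{120}$ and $\frac{49}{120}$, modulo $8\pi^2\mathbf Z$ [FS90]. The smallest gap in $\mathscr C$ is therefore $8\pi^2/120=\pi^2/15$.

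Consider the instantons of index one between the trivial connection and the first irreducible one. They have energy $\pi^2/15$. Their signed count is non-zero for every metric and every small regular perturbation [Frø02].

Let the perturbation tend to zero. This amount of energy permits neither bubbling nor breaking. Hence, for every $L$, there is an instanton on $X_L$ with these limits and this energy.

Apply Theorem 1.8 as $L\to\infty$. By (5.5), $m=1$, and by Remark 1.9, $S^1=\emptyset$. Parts (2) and (3) identify the ends and the area of $u^1$. ∎
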